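\documentclass[a4paper]{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Int}{int}

\title[Non-trapping surfaces need not be lens rigid]{CONFORMAL METRICS, CONJUGATE POINTS, AND THE FAILURE OF LENS RIGIDITY FOR NON-TRAPPING SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a compact non-trapping Riemannian surface need not be determined by its lens data. On a plane domain with two holes we construct uncountably many smooth, conformally Euclidean, non-trapping metrics which have the same scattering relation and the same travel times, and no two of which are related by an isometry fixing the boundary. This disproves the lens rigidity conjecture for non-trapping manifolds in its general form, where the boundary is not assumed to be convex. We also obtain a non-trapping surface on which the geodesic X-ray transform of functions has an infinite-dimensional kernel.
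\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a compact connected Riemannian manifold with smooth boundary. It is \emph{non-trapping} if every maximal geodesic has finite length. For a unit vector $y$ at a boundary point which does not point outwards, let $\gamma_y\colon[0,\tau(y)]\to M$ be the maximal geodesic with initial velocity $y$. The travel time and the scattering relation,
\begin{equation}\label{lens}
y\longmapsto \big(\tau(y),\ \dot\gamma_y(\tau(y))\big),
\end{equation}
form the \emph{lens data} of $g$. The manifold is \emph{lens rigid} if every metric with the same lens data is the pull-back of $g$ by a diffeomorphism fixing $\partial M$ pointwise. Within a conformal class, the linearisation of this problem is the question of injectivity of the \emph{geodesic X-ray transform}
\begin{equation}\label{xray}
If(y)=\int_0^{\tau(y)}f(\gamma_y(t))\,dt,\qquad f\in C^\infty(M).
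\end{equation}

For simple manifolds, lens rigidity is equivalent to the boundary rigidity problem of Michel \cite{Mi}. On simple surfaces it was proved by Mukhometov \cite{Mu} within a conformal class and by Pestov and Uhlmann \cite{PU} in general. Croke and Kleiner \cite{CK} gave examples that are not lens rigid, and these have trapped geodesics. It has been conjectured that all non-trapping manifolds are lens rigid (see the discussion in \cite{SU,SUVZ}). Positive results which allow conjugate points were obtained by Stefanov and Uhlmann \cite{SU} near certain generic metrics, by Vargo \cite{Va} for a class of analytic metrics, and by Stefanov, Uhlmann and Vasy \cite{SUV} in dimension at least three under a convex foliation condition. Guillarmou, Mazzucchelli and Tzou \cite{GMT} proved lens rigidity for non-trapping surfaces without conjugate points, with no assumption on the convexity of the boundary.

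We show that the conjecture fails for surfaces. In particular, the absence of conjugate points cannot be dropped from the theorem of \cite{GMT}. The closest earlier result in this direction that we know is due to Monard, Stefanov and Uhlmann \cite{MSU}. They showed that singularities of $f$ at conjugate points can cancel in \eqref{xray}, so that $If$ may be smooth while $f$ is not. We need exact cancellation, and we need it for the nonlinear problem. The difficulty lies with the geodesics that only graze the support of the perturbation. In our example each of them is led back, in at least one of its two directions, through the middle of that support, and still no geodesic is trapped.

The paper is organised as follows. In Section 2 we rewrite the problem as an equation for contact forms. In Section 3 we consider a pair of discs $P\subset P'$ such that every geodesic meeting the closure of $P'$ has a conjugate arc in $P$, and we solve the linearised equation up to finitely many obstructions (Proposition \ref{linear}). In Section 4 we solve the nonlinear equation (Proposition \ref{nonlinear}). In Section 5 we construct a non-trapping surface containing such a pair of discs, and prove the main results (Theorems \ref{main} and \ref{kernel}).

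Two of the ideas used are classical. Compensating the error of a conformal perturbation by a Nash--Moser iteration goes back to Guillemin's construction of Zoll metrics \cite{Gu}; see \cite{Ri} for a recent use near the round sphere, and \cite{BI} for the more flexible Finsler case. The finite-dimensional obstructions are handled by modifying terms, as in Moser \cite{Mo}.

\section{Conformal metrics and contact forms}

\subsection{Conjugacy of geodesic flows}
Let $(N,g)$ be an oriented Riemannian surface without boundary, not necessarily complete. Let $\pi\colon Y\to N$ be its unit tangent bundle, $\lambda$ the Liouville form, and $\iota(y)=-y$. Functions on $Y$ are called \emph{even} or \emph{odd} with respect to $\iota$. For an even function $c$, put
\[
\mu_c=e^c\lambda,
\]
and let $X_c$ be the Reeb field of $\mu_c$, with local flow $\varphi_c^t$. Then $\iota_*X_c=-X_c$, and $X_0$ is the geodesic vector field. If $f$ is a function on $N$, rescaling of unit vectors identifies the geodesic flow of $e^{2f}g$ with the flow of $X_{f\circ\pi}$.

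\begin{lem}\label{conj}
Let $M\subset N$ be a compact connected surface with smooth nonempty boundary, and let $f_1,f_2\in C_c^\infty(\Int M)$.
\begin{itemize}
\item[(i)] If $\Phi^*\mu_{f_1\circ\pi}=\mu_{f_2\circ\pi}$ for a diffeomorphism $\Phi$ of $Y$ with compact support in $\pi^{-1}(\Int M)$, then $e^{2f_1}g$ and $e^{2f_2}g$ have the same lens data on $M$.
\item[(ii)] If these metrics are related by an isometry fixing $\partial M$ pointwise, then $f_1=f_2$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), $\Phi$ conjugates the two geodesic flows preserving time, maps $\pi^{-1}(M)$ onto itself, and is the identity near $\pi^{-1}(\partial M)$. In (ii), both metrics equal $g$ near $\partial M$, so boundary normal coordinates show that the isometry is the identity there. It is also a holomorphic map of the Riemann surface $\Int M$, hence it is the identity everywhere.
\end{proof}

Recall that a compactly supported function $u$ on $Y$ determines a unique vector field $Z$ with $\mu_c(Z)=u$ and $L_Z\mu_c=(X_cu)\mu_c$. Its flow $\Psi_s$ satisfies
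\begin{equation}\label{contact}
\Psi_1^*\mu_c=\exp\Big(\int_0^1(X_cu)\circ\Psi_s\,ds\Big)\mu_c .
\end{equation}
If $u$ is odd, then $\Psi_s$ commutes with $\iota$.

\subsection{Norms}
We write $|\cdot|_l$ for the $C^l$-norm and $\|\cdot\|_l$ for the Sobolev $H^l$-norm. For a diffeomorphism $\Phi$ close to the identity, $|\Phi|_l$ is the $C^l$-norm of $\Phi-\mathrm{id}$, computed in a fixed embedding of $Y$ into a Euclidean space. We use the standard interpolation inequalities and their consequences for products, compositions, inverse maps and flows (see \cite{Ha}). For instance, for $l\ge1$,
\begin{equation}\label{standard}
|h\circ\Psi|_l\le C_l\big(|h|_l+|h|_1|\Psi|_l\big),\qquad |\Psi_s|_l\le C_l|Z|_l\quad(0\le s\le1),
\end{equation}
provided that $|\Psi|_1$ and $|Z|_1$ stay bounded.

A function $a$ depending on a map $p$ will be called \emph{tame} if
\[
|a|_l\le C_l(1+|p|_{l+d})\quad\text{for all } l,
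\]
where $d$ does not depend on $l$. When $p$ is close to a fixed map in a sufficiently high fixed norm, tameness is preserved by differentiation, products, compositions, and inversion of uniformly nondegenerate maps. The integer $d$ will be increased finitely many times.

\section{The linearised equation}

\subsection{A condition on conjugate points}
We call the open surface $N$ \emph{non-trapping} if every geodesic leaves every compact set in both directions. Let $P$ and $P'$ be concentric open discs in a coordinate chart of $N$, with $\overline P\subset P'$ and $\overline{P'}$ contained in the chart. Throughout Sections 3 and 4 we assume:
\begin{itemize}
\item[(C)] \emph{$N$ is non-trapping, and every maximal geodesic of $N$ that meets $\overline{P'}$ contains an arc which lies in $P$ and whose endpoints are conjugate along it.}
\end{itemize}
Choose a concentric disc $P_0$ strictly between $P$ and $P'$, and put
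\[
Q=\pi^{-1}(\overline{P'}),\qquad Q_0=\pi^{-1}(\overline{P_0}).
\]
Near $Q$ we use coordinates $(x,\theta)\in\R^2\times\R/2\pi\Z$, where $\theta$ is the angle with respect to an orthonormal frame. Thus $\pi(x,\theta)=x$, and $\iota$ is the rotation by half a turn in $\theta$.

In the iteration the projection $\pi$ will be replaced by a nearby smooth even map $p\colon Q\to\R^2$. For $v\in C_c^\infty(P)$, the function $v\circ p$ is then supported in $Q_0$, and we extend it by zero to $Y$.

\begin{prop}\label{linear}
There are a compact set $\mathcal K\subset Y$ containing $Q$, a finite-dimensional space $E$ of smooth even functions supported in $Q_0$, and integers $d,d_1\ge2$ with the following property. Let $c\in E$ and $|p-\pi|_{d_1}$ be sufficiently small. Then, for every smooth even $\rho$ supported in $Q$, the equation
\begin{equation}\label{homological}
X_cu+v\circ p=\rho+e
\end{equation}
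has a smooth solution $(u,v,e)$, where $u$ is odd and supported in $\mathcal K$, $v\in C_c^\infty(P)$, and $e\in E$. The solution is linear in $\rho$, depends continuously on $(c,p,\rho)$ in the $C^\infty$-topology, and satisfies
\begin{equation}\label{tame}
|u|_l+|v|_l+|e|_l\le C_l\big(|\rho|_{l+d}+(1+|p|_{l+d})|\rho|_d\big),\qquad l\ge0 .
\end{equation}
\end{prop}

The proof occupies the rest of this section.

\subsection{A model operator}
Put $n(\vartheta)=(\cos\vartheta,\sin\vartheta)$, and let $\Lambda=(1-\Delta)^{1/2}$ on $\R^2$. Fix $\zeta\in C_c^\infty(\R^2)$ and $m\in C_c^\infty(\R)$ with
\begin{equation}\label{partition}
\sum_{j\in\Z}m(\vartheta+j\pi)=1 .
\end{equation}

\begin{lem}\label{model}
Let $k(z,\vartheta,r)$ be smooth, supported in a fixed compact subset of $\R^2\times\R\times\R$, and suppose that $k(z,\vartheta,0)=\zeta(z)m(\vartheta)$. Then
\[
\iint k(z,\vartheta,r)\,\psi(z+rn(\vartheta))\,dr\,d\vartheta=2\pi\zeta\Lambda^{-1}\psi+B\psi,
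\]
where, for $l\ge0$,
\[
\|B\psi\|_{l+2}\le C_l\big((1+|k|_7)\|\psi\|_l+(1+|k|_{l+9})\|\psi\|_0\big).
\]
\end{lem}

\begin{proof}
Choose an even $\omega\in C_c^\infty(\R)$ with $\omega(0)=1$, and write
\[
k=\zeta(z)m(\vartheta)\omega(r)+rk_1(z,\vartheta,r).
\]
By \eqref{partition}, the first term gives $\zeta$ times the Fourier multiplier
\[
\int_0^\pi\widehat\omega(|\xi|\cos\vartheta)\,d\vartheta=\frac{2\pi}{|\xi|}+O(|\xi|^{-2}),\qquad |\xi|\to\infty .
\]

For the second term, suppose first that $k_1$ does not depend on $z$, and put $W(\vartheta,\tau)=\int k_1e^{ir\tau}dr$. The corresponding multiplier is
\[
\sigma(\xi)=-i\int W_\tau(\vartheta,n\cdot\xi)\,d\vartheta .
\]
The functions $W,W_\vartheta,W_\tau$ are bounded by $C|k_1|_3(1+|\tau|)^{-2}$. Let $|\xi|\ge1$. The region $|n\cdot\xi|\ge|\xi|/2$ contributes $O(|\xi|^{-2})$. In the region $|n\cdot\xi|\le 4|\xi|/5$ we have $|n'\cdot\xi|\ge3|\xi|/5$ and
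\[
W_\tau=\frac1{n'\cdot\xi}\Big(\frac{d}{d\vartheta}W(\vartheta,n\cdot\xi)-W_\vartheta\Big).
\]
After inserting a smooth cut-off in $n\cdot\xi/|\xi|$ and integrating by parts, we bound its contribution by
\[
C|k_1|_3\,|\xi|^{-1}\int(1+|n\cdot\xi|)^{-2}d\vartheta\le C|k_1|_3\,|\xi|^{-2}.
\]
Hence $|\sigma(\xi)|\le C|k_1|_3(1+|\xi|)^{-2}$.

In general, write $k_1=\int e^{i\eta\cdot z}k_{1,\eta}(\vartheta,r)\,d\eta$. Since
\[
(1+|\xi+\eta|)^{l+2}\le C_l\big((1+|\xi|)^{l+2}+(1+|\eta|)^{l+2}\big),
\]
the $H^{l+2}$-norm of the second term is at most
\[
C_l\int|k_{1,\eta}|_3\big(\|\psi\|_l+(1+|\eta|)^{l+2}\|\psi\|_0\big)d\eta .
\]
This is bounded by $C_l(|k_1|_6\|\psi\|_l+|k_1|_{l+8}\|\psi\|_0)$, and $|k_1|_l\le C_l(1+|k|_{l+1})$.
\end{proof}

\subsection{Solution up to a remainder}
For the moment, let $c$ range over a small ball in an arbitrary finite-dimensional space of smooth even functions supported in $Q_0$.

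\begin{lem}\label{parametrix}
For $c$ small and $p$ close to $\pi$ there are linear operators $\rho\mapsto u,\,v,\,K\rho$, defined on smooth even functions supported in $Q$, such that
\[
X_cu+v\circ p=\rho+K\rho .
\]
Here $u$ is odd and supported in a fixed compact set, $v\in C_c^\infty(P)$, and both satisfy \eqref{tame}. The function $K\rho$ is even and supported in $Q_0$, and
\begin{equation}\label{Kest}
\|K\rho\|_{l+1}\le C_l\big(\|\rho\|_l+(1+|p|_{l+d})\|\rho\|_3\big),\qquad l\ge3 .
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: flow boxes.} Let $y\in Q$. By (C), the geodesic of $y$ has conjugate times $t_1<t_2$ between which it lies in $P$. Choose a compact interval $J$ containing $[t_1,t_2]$ in its interior, on which the geodesic still lies in $P$, and a slightly larger open interval $J'$ containing $J$ and $0$. There are no periodic orbits, so for a small disc $D$ through $y$, transversal to $X_0$, the map
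\[
(z,t)\longmapsto\varphi_c^t(z)
\]
defines coordinates on a neighbourhood of $\overline D\times\overline{J'}$, in which $X_c=\partial_t$. We may assume that $\overline D\times J$ projects into $P$.

For $c=0$, let $\nu(z,t)\in\R^2$ be the $z$-component of the vertical field $V=\partial_\theta$. The fields $X_0,V,[X_0,V]$ are independent, so $\nu\wedge\partial_t\nu\ne0$ and $\arg\nu$ is strictly monotone in $t$. Conjugacy means that $\nu(y,t_1)$ and $\nu(y,t_2)$ are parallel. Thus $\arg\nu(y,\cdot)$ changes by more than $\pi$ along $J$. After shrinking $D$, we can choose $m$ satisfying \eqref{partition} whose support lies, for every $z\in\overline D$, in the interior of $\arg\nu(z,J)$.

Fix discs $y\in D_0\Subset D_1\Subset D_2\Subset D$. Finitely many of the boxes $D_0\times J'$ cover $Q$. Let $\{\beta\}$ be a subordinate partition of unity on $Q$, independent of $c$. Since $\rho$ is even, it is the sum of the functions $h+\iota^*h$ with $h=\beta\rho/2$. It suffices to treat one such $h$.

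For a function $F$ with compact support in the box, write $\bar F(z)=\int F(z,t)\,dt$. Fix $\chi\in C_c^\infty(\Int J)$ with integral one. Then
\begin{equation}\label{transport}
F=\bar F\chi+X_c(TF),\qquad TF(z,t)=\int_{-\infty}^t(F-\bar F\chi)(z,t')\,dt',
\end{equation}
and $TF$ has compact support in the box.

\emph{Step 2: the correction $v$.} The functions $(p,\theta)$ are coordinates on $Q$. Let $R_s$ be the rotation $\theta\mapsto\theta+s$ in these coordinates. It is defined on $p^{-1}(P_0)$ and preserves the fibres of $p$. Since $p$ is even, $R_\pi=\iota$. For $|s|\le s_0$ small and $(z,t)\in\overline D\times J$, write
\[
R_s(z,t)=\big(z+s\,\nu(z,t,s),\ t'(z,t,s)\big).
\]
For $c=0$, $p=\pi$ and $s=0$ this is the vector $\nu$ of Step 1. Put
\[
\vartheta=\arg\nu(z,t,s),\qquad r=s|\nu(z,t,s)| .
\]
At $s=0$ the Jacobian of $(t,s)\mapsto(\vartheta,r)$ has absolute value $|\nu|\,|\partial_t\vartheta|>0$. For small $s_0$ this map is therefore a diffeomorphism of $J\times[-s_0,s_0]$ onto its image. The number $s_0$ can be chosen uniformly for $c$ small and $p$ close to $\pi$. Define
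\[
b(z,t)=m(\vartheta)\,|\nu|\,|\partial_t\vartheta|\,\big|_{s=0},\qquad
\psi=\frac1{2\pi}\,\zeta_1\Lambda\bar h,\qquad w=b(z,t)\psi(z),
\]
where $\zeta_1\in C_c^\infty(D_1)$ equals one near $\overline{D_0}$. The function $w$ is supported in a fixed compact subset of $D\times\Int J$, and we extend it by zero. Finally, define $v\in C_c^\infty(P)$ by
\[
v\circ p=\int_0^{2\pi}w\circ R_s\,ds .
\]

Let $\omega\in C_c^\infty(-s_0,s_0)$ equal one near $0$, and put $\omega_1(s)=1-\omega(s)-\omega(s-\pi)$ on the circle. Then
\begin{equation}\label{split}
v\circ p=F+\iota^*F+G,
\end{equation}
where
\[
F=\int\omega(s)\,w\circ R_s\,ds,\qquad G=\int\omega_1(s)\,w\circ R_s\,ds .
\]
The function $G$ is even.

\emph{Step 3: nearly parallel geodesics.} For small $s_0$, $F$ is supported in $D_2\times\Int J$. Take $\zeta\in C_c^\infty(D)$ equal to one on $D_2$. Changing variables from $(t,s)$ to $(\vartheta,r)$, we obtain
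\[
\bar F(z)=\iint k(z,\vartheta,r)\,\psi(z+rn(\vartheta))\,dr\,d\vartheta,
\]
where
\[
k=\zeta(z)\,\omega(s)\,b(R_s(z,t))\,\Big|\frac{\partial(t,s)}{\partial(\vartheta,r)}\Big| .
\]
The function $k$ is tame and compactly supported, and $b$ was chosen so that $k(z,\vartheta,0)=\zeta(z)m(\vartheta)$. By Lemma \ref{model},
\[
\bar F-\bar h=\zeta\Lambda^{-1}(\zeta_1-1)\Lambda\bar h+B\psi .
\]
The first term is a fixed smoothing operator applied to $\bar h$, because $\zeta_1=1$ near $\overline{D_0}$. Since $\|\psi\|_{l-1}\le C_l\|\rho\|_l$, the function $(\bar F-\bar h)\chi$ satisfies the bound \eqref{Kest}. It is supported over $P$, and by \eqref{transport},
\begin{equation}\label{near}
F=h+(\bar F-\bar h)\chi+X_c\,T(F-h).
\end{equation}

\emph{Step 4: transversal geodesics.} Let $\chi_0$ be an even bump function with integral one and small support. Put
\[
G_1=\int\chi_0(t)\,G\circ\varphi_c^t\,dt,\qquad
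u_1=-\int\chi_0(t)\int_0^tG\circ\varphi_c^{t'}\,dt'\,dt .
\]
Then $G_1$ is even, $u_1$ is odd, both are supported in $Q_0$, and
\begin{equation}\label{far}
G=G_1+X_cu_1 .
\end{equation}
We can write
\[
G_1(y)=\iint a(y,t,s)\,\psi(\mathbf z(y,t,s))\,dt\,ds,
\]
where $\mathbf z$ is the $z$-coordinate of $R_s\varphi_c^t(y)$. The amplitude $a$ is tame, and may be taken with compact support in the domain of $\mathbf z$.

The matrix $\partial\mathbf z/\partial(t,s)$ is invertible on the support of $a$. Indeed, this means that $(R_s)_*X_c$, $X_c$ and the generator of $R_s$ are independent. For $c=0$ and $p=\pi$, the last field is vertical, and the first two project to unit vectors making the angle $s$. On the support of $\omega_1$ this angle stays away from $0$ and $\pi$. The independence persists for nearby $c$ and $p$.

Thus every first derivative of $\psi\circ\mathbf z$ with respect to $y$ equals $(a_1\partial_t+a_2\partial_s)(\psi\circ\mathbf z)$ with tame coefficients $a_1,a_2$. Differentiate $G_1$ a total of $l$ times, integrating by parts each time. The resulting amplitude is a sum of products of derivatives of $a,a_1,a_2$ of total order $l$. By interpolation and the Sobolev embedding,
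\[
|G_1|_l\le C_l(1+|p|_{l+d})|\psi|_0\le C_l(1+|p|_{l+d})\|\rho\|_3 .
\]
So $G_1$ satisfies \eqref{Kest} as well.

\emph{Step 5.} Put $u_2=T(F-h)$ and $F_1=(\bar F-\bar h)\chi$. From \eqref{split}, \eqref{near} and \eqref{far},
\[
X_c(\iota^*u_2-u_2-u_1)+v\circ p=(h+\iota^*h)+(F_1+\iota^*F_1+G_1).
\]
Summing over the boxes gives the required identity. The bound \eqref{tame} for $u$ and $v$ follows from their formulas and the product and composition estimates.
\end{proof}

\subsection{Removing the remainder}

\begin{proof}[Proof of Proposition \ref{linear}]
Write $K_{c,p}$ for the operator of Lemma \ref{parametrix}. Let $\mathcal H$ be the space of even $H^4$-functions supported in $Q_0$. Smooth functions are dense in $\mathcal H$. By \eqref{Kest}, $K_{0,\pi}$ extends to a compact operator on $\mathcal H$. Hence there is a finite-dimensional space $E\subset\mathcal H$ of smooth functions such that
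\[
L_{c,p}\colon\mathcal H\oplus E\to\mathcal H,\qquad (\sigma,e)\mapsto\sigma+K_{c,p}\sigma-e,
\]
is onto for $c=0$, $p=\pi$. Fix a bounded right inverse $S$ of $L_{0,\pi}$. From now on, $c\in E$.

For sufficiently large $d_1$, the operator $K_{c,p}$ on $\mathcal H$ depends continuously in norm on $c$ and on $p\in C^{d_1}$. To see this, fix a smooth $\sigma$. By the explicit formulas, $K_{c,p}\sigma$ is continuous in $(c,p)$ with values in $C^0$. It is bounded in $H^5$, so it is continuous with values in $H^4$. The operators are also uniformly bounded from $H^3$ to $H^4$, and the unit ball of $\mathcal H$ is precompact in $H^3$. This gives continuity in norm.

It follows that $S(L_{c,p}S)^{-1}$ is a uniformly bounded right inverse of $L_{c,p}$ for $(c,p)$ near $(0,\pi)$. Applying it to $-K_{c,p}\rho$, we get $(\sigma,e)$ such that $\tilde\rho=\rho+\sigma$ satisfies
\[
\tilde\rho+K_{c,p}\tilde\rho=\rho+e,\qquad \|\tilde\rho\|_4+\|e\|_4\le C\|\rho\|_4 .
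\]
By this equation, \eqref{Kest} and induction on $l$, the function $\tilde\rho$ is smooth and
\[
\|\tilde\rho\|_l\le C_l\big(\|\rho\|_l+(1+|p|_{l+d})\|\rho\|_4\big).
\]
Lemma \ref{parametrix}, applied to $\tilde\rho$, now gives \eqref{homological} and \eqref{tame}. Continuity in the $C^\infty$-topology follows from continuity in a low norm and these bounds, by interpolation.
\end{proof}

\section{The nonlinear equation}

We now show that any small conformal change in the annulus $P'\setminus\overline P$ can be compensated inside $P$, up to a term from $E$.

\begin{prop}\label{nonlinear}
Let $\mathcal A\subset C_c^\infty(P'\setminus\overline P)$ be a finite-dimensional space. For $a$ in a small closed ball of $\mathcal A$ centred at $0$, there are a smooth function $f(a)$ on $N$, an element $c(a)\in E$, and a diffeomorphism $\Phi(a)$ supported in $\mathcal K$, such that
\begin{equation}\label{goal}
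\Phi(a)^*\mu_{f(a)\circ\pi}=\mu_{c(a)},\qquad \supp\,(f(a)-a)\subset\overline P .
\end{equation}
The maps $f$ and $c$ are continuous in the $C^\infty$-topology, and $f(0)=0$.
\end{prop}

\begin{proof}
We use smoothing operators $S_t$ given by convolution in $(x,\theta)$. Take a Schwartz function whose Fourier transform equals one near the origin, rescale it to width $1/t$, and cut it off smoothly at the radius $t^{-1/2}$. The discarded part decays faster than any power of $t$, together with its derivatives. Thus $S_t$ preserves evenness, enlarges supports by at most $t^{-1/2}$, and satisfies
\[
|S_th|_{l+k}\le C_{l,k}\,t^k|h|_l,\qquad |h-S_th|_0\le C_l\,t^{-l}|h|_l .
\]

\emph{The iteration.} Let $t_0$ be large and $t_{j+1}=t_j^{3/2}$. Start with $f_0=a$, $c_0=0$, $\Phi_0=\mathrm{id}$. At each step $\Phi_j$ is a contact diffeomorphism commuting with $\iota$, and we define the even function $\rho_j$ by
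\begin{equation}\label{error}
\Phi_j^*\mu_{f_j\circ\pi}=e^{\rho_j}\mu_{c_j}.
\end{equation}
Near $Q$ put $p=\pi\circ\Phi_j$ and $\tilde p=\pi+S_{t_j}(p-\pi)$. By Proposition \ref{linear}, we solve
\begin{equation}\label{step}
X_{c_j}u+v\circ\tilde p=-S_{t_j}\rho_j+e .
\end{equation}
Let $\Psi_s$ be the contact flow of $u$ with respect to $\mu_{c_j}$, and put
\[
f_{j+1}=f_j+v,\qquad c_{j+1}=c_j+e,\qquad \Phi_{j+1}=\Phi_j\circ\Psi_1 .
\]
By \eqref{contact},
\begin{equation}\label{newerror}
\rho_{j+1}=(\rho_j+v\circ p)\circ\Psi_1+\int_0^1(X_{c_j}u)\circ\Psi_s\,ds-e .
\end{equation}

\emph{Estimates for one step.} Put
\[
\varepsilon_j=|\rho_j|_0,\qquad N_j(l)=1+|\rho_j|_l+|\Phi_j|_l,\qquad q=2d+2,\qquad A=d_1+4q+4 .
\]
We assume inductively that:
\begin{itemize}
\item[(a)] $|\Phi_j|_{d_1}$, $|f_j|_{d_1}$ and $c_j$ are smaller than a fixed small constant, so that Proposition \ref{linear} applies to $(c_j,\tilde p)$;
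\item[(b)] $\supp\rho_j$ lies in a fixed compact subset of $\Int Q$;
\item[(c)] $\varepsilon_j\le t_j^{-A}$.
\end{itemize}
The constants below do not depend on $j$, $t_0$ or $a$. By (a) and \eqref{error}, $|\rho_j|_1$ is bounded. From \eqref{tame} and the smoothing inequalities we obtain
\begin{align}
|u|_l+|v|_l+|e|_l&\le C_l\,t_j^{\,l+2d}\varepsilon_j,\label{small}\\
|u|_{l+2}+|v|_l+|e|_l&\le C_l\,t_j^{\,q}N_j(l).\label{high}
\end{align}
In particular $|u|_2+|v|_1\le1$ when $t_0$ is large. Hence \eqref{standard}, \eqref{newerror} and \eqref{high} give
\[
N_{j+1}(l)\le C_l\,t_j^{\,q}N_j(l),\qquad l\ge1 .
\]
Since $t_0\cdots t_{j-1}\le t_j^2$ and $C_l^{\,j}\le C_l't_j$, we conclude that
\begin{equation}\label{growth}
N_j(l)\le C_l\,t_j^{2q+1}.
\end{equation}

Put $h=S_{t_j}\rho_j+v\circ\tilde p$. Substituting \eqref{step} into \eqref{newerror}, we get
\begin{align*}
\rho_{j+1}={}&(\rho_j-S_{t_j}\rho_j)\circ\Psi_1+(v\circ p-v\circ\tilde p)\circ\Psi_1\\
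&+(h\circ\Psi_1-h)+\int_0^1\big((X_{c_j}u)\circ\Psi_s-X_{c_j}u\big)\,ds .
\end{align*}
The first two terms are bounded by $C_lt_j^{-l}N_j(l)$, and the last two by $C(|h|_1+|u|_2)|u|_1$. Therefore, for every $l$,
\begin{equation}\label{quadratic}
\varepsilon_{j+1}\le C\,t_j^{2q}\varepsilon_j^2+C_l\,t_j^{2q+1-l}.
\end{equation}
Also, $|\Phi_{j+1}-\Phi_j|_l\le C_lN_j(l+1)|u|_{l+1}$ for $l\ge1$. Together with \eqref{small} and \eqref{growth}, this yields
\begin{equation}\label{increments}
|\Phi_{j+1}-\Phi_j|_l+|f_{j+1}-f_j|_l+|c_{j+1}-c_j|_l\le C_l\,t_j^{\,l+3q+1}\varepsilon_j .
\end{equation}

\emph{Closing the induction.} Fix $l>3A/2+2q+2$ in \eqref{quadratic}. Since $A/2\ge2q+2$, condition (c) passes to $j+1$ when $t_0$ is large. By \eqref{increments}, the increments in the $C^{d_1}$-norm are at most $Ct_j^{-1}$. Their sum is as small as we wish, which gives (a).

For (b), note that by \eqref{step} the function $X_{c_j}u$ is supported in $\supp(S_{t_j}\rho_j)\cup Q_0$, although $u$ itself is not. So \eqref{newerror} shows that $\supp\rho_{j+1}$ lies within distance $Ct_j^{-1/2}$ of $\supp\rho_j\cup Q_0$. The sum of these distances is small for large $t_0$. Finally, having fixed $t_0$, we take the ball in $\mathcal A$ so small that (a) and (c) hold for $j=0$.

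\emph{Convergence.} Suppose that $\varepsilon_j=O(t_j^{-B})$ for some $B\ge A$. Then \eqref{quadratic}, with $l$ large, gives $\varepsilon_j=O(t_j^{-4(B-q)/3})$, and $4(B-q)/3\ge B+1$. Thus $\varepsilon_j=O(t_j^{-B})$ for every $B$, uniformly in $a$. By \eqref{increments}, the sequences $f_j$, $c_j$, $\Phi_j$ converge in $C^\infty$, uniformly in $a$. The limit of $\Phi_j$ is $C^1$-close to the identity and supported in $\mathcal K$, so it is a diffeomorphism. Passing to the limit in \eqref{error} gives \eqref{goal}. Every step is continuous in $a$, hence so are the limits. For $a=0$ all corrections vanish.
\end{proof}

\section{A non-trapping surface that is not lens rigid}

\subsection{Definition of the surface}
The surface consists of a rotationally symmetric cap and a flat part with two channels. It depends on a parameter $r_0\in(0,1)$.

\emph{The cap.} Put $R=\sqrt2$. On the disc $r<R$, with polar coordinates $(r,\phi)$, consider the metric
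\begin{equation}\label{cap}
H(r)^2dr^2+r^2d\phi^2 .
\end{equation}
We first define $H$ on $[1,R)$, independently of $r_0$. Choose a smooth function $r(t)$ on an interval $[-t_*,0]$ which increases from $1$ to $R$, is linear near $-t_*$, has $r'>0$ for $t<0$, and extends smoothly by the constant $R$ to $t\ge0$. Put $H=dt/dr$. Rescaling $t$, we can arrange that
\begin{equation}\label{flare}
H(1)\le1,\qquad 2\int_1^R\frac{H\,dr}{\sqrt{r^2-1}}\le\frac\pi4 .
\end{equation}
On $[0,1)$ we take a smooth convex combination of the constant $H(1)$ and the function
\[
H_0(r)=\frac{1+r^2/2}{\sqrt{1-r^2}},
\]
which equals $H_0$ on $[0,r_0]$ and $H(1)$ near $r=1$. Then $H\le H_0$ on $[0,1)$, and \eqref{cap} is a smooth metric. (Metrics of the form $h(r)^2dr^2/(1-r^2)+r^2d\phi^2$ are familiar from the theory of Tannery surfaces \cite{Be}.) The rim $r=R$ is a geodesic of length $\ell=2\pi R$, and the metric extends smoothly across it by a flat one.

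\emph{The flat part.} In the Euclidean plane let $\Pi=(0,\ell)\times\{0\}$ and $\mathbf e_\alpha=(\sin\alpha,\cos\alpha)$. Put
\[
\alpha_1=-\frac\pi4,\qquad\alpha_2=\frac\pi{12},\qquad\alpha_3=\frac\pi6,\qquad\alpha_4=\frac\pi4,
\]
and consider the four open strips
\[
T_i=\{z=x+s\,\mathbf e_{\alpha_i}\ \vert\ x\in\Pi,\ s>0,\ (z,\mathbf e_{\alpha_i})<L\}.
\]
The \emph{end} of $T_i$ is its open side on the line $(z,\mathbf e_{\alpha_i})=L$. It has length $\ell\cos\alpha_i$. We fix $L$ so large that the outer half $\{(z,\mathbf e_{\alpha_i})\ge L/2\}$ of each strip is at a positive distance from the other strips, and $\arctan(2\ell/L)<\pi/48$.

\emph{The gluing.} To the open cap and the planar domain $T_1\cup\dots\cup T_4$ we add three open segments, along which we make the following isometric, orientation-compatible identifications:
\begin{itemize}
\item[(i)] the rim of the cap, with one point $o$ removed, is glued to $\Pi$;
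\item[(ii)] the end of $T_1$ is glued to the middle part of the longer end of $T_2$;
\item[(iii)] the end of $T_4$ is glued to the middle part of the longer end of $T_3$.
\end{itemize}
The segments in (ii) and (iii) will be called \emph{gates}. No other boundary points are added. The result is a smooth oriented Riemannian surface $(N,g)$ without boundary.

The union of the strips is star-shaped, so (i) produces a topological disc. The two pairs of ends in (ii) and (iii) do not interlace. Hence $N$ is diffeomorphic to a sphere with three punctures.

\subsection{Geodesics}
In the cap a unit speed geodesic has the Clairaut integral $\kappa=r^2\dot\phi$, with $|\kappa|<R$. It attains the minimal radius $|\kappa|$ once and reaches the rim transversally, in finite time, in both directions. If it enters through $\Pi$ with velocity $-\mathbf e_\alpha$, then $\kappa=-R\sin\alpha$. Unless it runs into the missing point $o$, it comes out with velocity $\mathbf e_{-\alpha}$.

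\begin{lem}\label{nontrapping}
The surface $N$ is non-trapping.
\end{lem}

\begin{proof}
Suppose that a geodesic stays in a compact set for all positive times. It cannot run along $\Pi$ or along a gate, and it cannot stay in the cap or in the planar domain. So it crosses $\Pi$ or the gates infinitely often.

Just before or after crossing a gate, the geodesic traverses the outer half of a strip $T_i$. Its direction there is within $\pi/48$ of $\pm\mathbf e_{\alpha_i}$. In particular, it moves upwards when approaching a gate and downwards after crossing one. Consequently the following events repeat cyclically: an ascent from $\Pi$ to a gate, a descent along the strip on the other side of that gate, and a passage through the cap.

After a descent along $T_j$, the geodesic leaves the cap in a direction within $\pi/48$ of $\mathbf e_{-\alpha_j}$. It can reach another gate only if $-\alpha_j$ is one of $\alpha_1,\dots,\alpha_4$, that is, only if $j=1$ or $j=4$. Its next ascent is then along $T_4$ or $T_1$, and the following descent is along $T_3$ or $T_2$. After that it cannot reach a gate, a contradiction. The same argument applies to negative times.
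\end{proof}

\begin{lem}\label{conditionC}
If $r_0$ is close enough to $1$, then (C) holds with $P'=\{r<r_0\}$ and $P=\{r<r_1\}$ for some $r_1<r_0$.
\end{lem}

\begin{proof}
\emph{Conjugate points.} Consider first the metric \eqref{cap} with $H=H_0$ on the disc $r<1$. Along a geodesic with $|\kappa|<1$ introduce a new time $\sigma\in(-\pi/2,\pi/2)$ by
\[
r^2=\kappa^2+(1-\kappa^2)\sin^2\sigma .
\]
The arc length then satisfies
\[
ds=\Big(1+\frac{r^2}2\Big)d\sigma=(A_\kappa+B_\kappa\sin^2\sigma)\,d\sigma,\qquad
A_\kappa=1+\frac{\kappa^2}2,\quad B_\kappa=\frac{1-\kappa^2}2 .
\]
The normal component of the Killing field $\partial_\phi$ is $\pm\sqrt{r^2-\kappa^2}$, so $\sin\sigma$ solves the scalar Jacobi equation. A second solution is
\[
\sin\sigma\int\frac{ds}{\sin^2\sigma}=B_\kappa\,\sigma\sin\sigma-A_\kappa\cos\sigma .
\]
It vanishes at $\pm\sigma_\kappa$, where $\sigma_\kappa\in(0,\pi/2)$ is the solution of $\sigma\tan\sigma=A_\kappa/B_\kappa$. This solution is continuous in $\kappa$. Hence, for every $\eta>0$ there is $r_\eta<1$ such that each geodesic with $|\kappa|\le1-\eta$ has an arc with conjugate endpoints in $\{r\le r_\eta\}$.

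\emph{The two ends of a passage.} We return to the actual cap. For $1/2\le|\kappa|<1$, the total change of $\phi$ during one passage is
\[
\Theta=2\int_{|\kappa|}^R\frac{|\kappa|\,H\,dr}{r\sqrt{r^2-\kappa^2}} .
\]
Since $H\le H_0$, the region $r<1$ contributes at most
\[
\int_{-\pi/2}^{\pi/2}\frac{|\kappa|}{r^2}\Big(1+\frac{r^2}2\Big)d\sigma=\pi+\frac{\pi|\kappa|}2\le\frac{3\pi}2 .
\]
By \eqref{flare}, the region $r>1$ contributes at most $\pi/4$. It contributes at least $\frac12\int_1^RH\,dr$. Thus $\Theta$ lies in a compact subinterval of $(0,2\pi)$ which does not depend on $r_0$. Therefore there is $\delta>0$, independent of $r_0$, such that at least one end of the passage lies at a distance at least $\delta$ from $o$ along the rim.

\emph{The channels.} Consider a geodesic leaving a point of $[\delta,\ell-\delta]\times\{0\}$ with velocity $\mathbf e_{\pm\pi/4}$. This corresponds to $|\kappa|=1$. It runs along $T_1$ or $T_4$, crosses a gate perpendicularly, and descends along $T_2$ or $T_3$. It then enters the cap with Clairaut integral of absolute value at most $R\sin(\pi/6)<3/4$.

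By compactness there is $\eta\in(0,1/4)$ such that every geodesic leaving this segment with $1-\eta\le|\kappa|\le1$ also returns to the cap, with Clairaut integral of absolute value less than $3/4$. This involves only the flat part, so $\eta$ does not depend on $r_0$.

\emph{Conclusion.} Choose $r_\eta<r_1<r_0<1$. A geodesic meeting $\overline{P'}$ has a passage through the cap with $|\kappa|\le r_0$. If $|\kappa|\le1-\eta$, this passage contains the required arc. Otherwise, in at least one direction the geodesic leaves the cap through $[\delta,\ell-\delta]\times\{0\}$. It then returns with Clairaut integral of absolute value less than $3/4<1-\eta$, and this second passage contains the required arc.
\end{proof}

\subsection{Failure of rigidity}
Fix $r_0$ and $r_1$ as in Lemma \ref{conditionC}, and let $\mathcal K$ and $E$ be given by Proposition \ref{linear}. Choose a compact surface $M\subset N$ with smooth boundary, diffeomorphic to a disc with two holes, which contains $\pi(\mathcal K)$ in its interior. By Lemma \ref{nontrapping}, $(M,g)$ is non-trapping. By Koebe's theorem, the planar surface $N$ is conformally equivalent to a plane domain. So we may regard $M$ as the closure of a smooth bounded domain in $\R^2$, and $g$ as a conformally Euclidean metric on it.

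\begin{thm}\label{main}
For every $n\ge1$, every $C^\infty$-neighbourhood of zero contains a compact set $\mathcal F\subset C_c^\infty(\Int M)$ of topological dimension at least $n$ with the following properties. The metrics $e^{2f}g$, $f\in\mathcal F$, are non-trapping and have the same lens data, and no two of them are related by an isometry fixing $\partial M$ pointwise. In particular, there are smooth compact non-trapping surfaces that are not lens rigid, even within their conformal class.
\end{thm}

\begin{proof}
Apply Proposition \ref{nonlinear} to a space $\mathcal A$ of dimension $n+\dim E$, and consider the continuous map $a\mapsto c(a)\in E$ on an arbitrarily small closed ball. A continuous map from a compact metric space of dimension $n+k$ to $\R^k$ has a fibre of dimension at least $n$ (see \cite[Theorem VI 7]{HW}). Let $\mathcal B$ be such a fibre, and put $\mathcal F=f(\mathcal B)$. Since $f(a)=a$ outside $\overline P$, the map $f$ is injective. Thus $\mathcal F$ is homeomorphic to $\mathcal B$.

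For $a,a'\in\mathcal B$, equation \eqref{goal} gives
\[
\big(\Phi(a)\circ\Phi(a')^{-1}\big)^*\mu_{f(a)\circ\pi}=\mu_{f(a')\circ\pi}.
\]
By Lemma \ref{conj}, the two metrics have the same lens data, and for $a\ne a'$ they are not related by an isometry fixing the boundary.

Finally, each $g$-geodesic starting in $M$ reaches the open set $N\setminus M$ in finite time. By compactness, this remains true for all metrics that are $C^2$-close to $g$.
\end{proof}

\begin{thm}\label{kernel}
On the non-trapping surface $(M,g)$, the kernel of the geodesic X-ray transform \eqref{xray} on $C_c^\infty(\Int M)$ is infinite-dimensional.
\end{thm}

\begin{proof}
Apply Proposition \ref{linear} with $c=0$, $p=\pi$ and $\rho=a\circ\pi$, where $a\in C_c^\infty(P'\setminus\overline P)$. The term $e$ is linear in $a$, so it vanishes on a subspace of finite codimension. For $a$ in this subspace, $(a-v)\circ\pi=X_0u$, and $u$ vanishes over $\partial M$. Hence $I(a-v)=0$. Since $v$ is supported in $P$, the map $a\mapsto a-v$ is injective.
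\end{proof}

\begin{remark}
Write the metrics of Theorem \ref{main} as $w(x)^{-2}|dx|^2$. We obtain different smooth sound speeds $w$ on a plane domain which coincide near the boundary, trap no rays, and have the same lens data. By the Maupertuis principle, the Newton equations with the potentials $-\frac12w^{-2}$ have, at zero energy, the same scattering relation and the same abbreviated actions.
\end{remark}

Our surface is not simply connected and its boundary is not convex. Both features come from the channels, which return the grazing geodesics to the cap. The results above make no claim about the narrower version of the conjecture in which the boundary is assumed to be strictly convex.

\begin{thebibliography}{99}

\bibitem{Be} A. L. Besse, \emph{Manifolds all of whose geodesics are closed}, Springer, 1978.

\bibitem{BI} D. Burago, S. Ivanov, Boundary distance, lens maps and entropy of geodesic flows of Finsler metrics, \emph{Geom. Topol.} \textbf{20} (2016), 469--490.

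\bibitem{CK} C. B. Croke, B. Kleiner, Conjugacy and rigidity for manifolds with a parallel vector field, \emph{J. Differential Geom.} \textbf{39} (1994), 659--680.

\bibitem{GMT} C. Guillarmou, M. Mazzucchelli, L. Tzou, Boundary and lens rigidity for non-convex manifolds, \emph{Amer. J. Math.} \textbf{143} (2021), 533--575.

\bibitem{Gu} V. Guillemin, The Radon transform on Zoll surfaces, \emph{Adv. Math.} \textbf{22} (1976), 85--119.

\bibitem{Ha} R. S. Hamilton, The inverse function theorem of Nash and Moser, \emph{Bull. Amer. Math. Soc.} \textbf{7} (1982), 65--222.

\bibitem{HW} W. Hurewicz, H. Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{Mi} R. Michel, Sur la rigidit\'e impos\'ee par la longueur des g\'eod\'esiques, \emph{Invent. Math.} \textbf{65} (1981), 71--83.

\bibitem{MSU} F. Monard, P. Stefanov, G. Uhlmann, The geodesic ray transform on Riemannian surfaces with conjugate points, \emph{Comm. Math. Phys.} \textbf{337} (2015), 1491--1513.

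\bibitem{Mo} J. Moser, Convergent series expansions for quasi-periodic motions, \emph{Math. Ann.} \textbf{169} (1967), 136--176.

\bibitem{Mu} R. G. Mukhometov, The reconstruction problem of a two-dimensional Riemannian metric, and integral geometry, \emph{Dokl. Akad. Nauk SSSR} \textbf{232} (1977), 32--35.

\bibitem{Ri} \emph{On the richness of dynamics of geodesic flows on nearly round spheres}, preprint, arXiv:2612.33427.

\bibitem{PU} L. Pestov, G. Uhlmann, Two dimensional compact simple Riemannian manifolds are boundary distance rigid, \emph{Ann. of Math.} \textbf{161} (2005), 1093--1110.

\bibitem{SU} P. Stefanov, G. Uhlmann, Local lens rigidity with incomplete data for a class of non-simple Riemannian manifolds, \emph{J. Differential Geom.} \textbf{82} (2009), 383--409.

\bibitem{SUV} P. Stefanov, G. Uhlmann, A. Vasy, Local and global boundary rigidity and the geodesic X-ray transform in the normal gauge, \emph{Ann. of Math.} \textbf{194} (2021), 1--95.

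\bibitem{SUVZ} P. Stefanov, G. Uhlmann, A. Vasy, H. Zhou, Travel time tomography, \emph{Acta Math. Sin. (Engl. Ser.)} \textbf{35} (2019), 1085--1114.

\bibitem{Va} J. Vargo, A proof of lens rigidity in the category of analytic metrics, \emph{Math. Res. Lett.} \textbf{16} (2009), 1057--1069.

\end{thebibliography}

\end{document}
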